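# Infinitely many branches of travelling waves for the planar Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that infinitely many branches of finite-energy travelling waves of the planar Gross–Pitaevskii equation issue from the speed of sound. We also prove that energy is quantized in this limit, and that the energy minimizer with small prescribed momentum is unique. The main step is the spectral analysis of KP-I lumps of arbitrary order $k$: the linearized operator has nullity $2k$ and Morse index $k^2$.

## 1. Introduction

Travelling waves of the Gross–Pitaevskii equation solve
$$ic\,\partial_1U+\Delta U+(1-|U|^2)U=0\quad\text{in }\mathbb R^2.\tag{1.1}$$
Their energy is $E=\int\frac12|\nabla U|^2+\frac14(1-|U|^2)^2$. If $U=\sqrt{1-\eta}\,e^{i\varphi}$ has no zeros, its momentum is $P=\frac12\int\eta\,\partial_1\varphi$. Throughout, $0<c<\sqrt2$ and
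$$\varepsilon=\sqrt{2-c^2},\qquad n=\tfrac12k(k+1),\qquad p_*=\tfrac{4\pi}3,\qquad e_*=\sqrt2\,p_*.$$
As $\varepsilon\to0$, (1.1) formally reduces to the stationary KP-I equation
$$N_{xxxx}+3(N^2)_{xx}-\Delta N=0.\tag{1.2}$$
A *lump of order $k$* is a smooth real solution $N=2\partial_x^2\log\tau$, where $\tau$ is a polynomial with leading part $(x^2+y^2)^n$. Higher-order lumps were discovered by Pelinovsky and Stepanyants [PS].

Chiron and Scheid [CS] found numerically that higher lumps generate branches of (1.1) other than the Jones–Roberts branch. We prove that this happens for every order.

### Previous results

- A nonconstant finite-energy wave exists for almost every subsonic speed (Bellazzini–Ruiz [BR]), and in fact for every subsonic speed (Gui–Lai–Qin–Wei [GLQW]).
- Minimizers of $E$ at fixed momentum exist [BGS1] and form an orbitally stable set [CM]. They are unique for large momentum [CP]. For small momentum, they converge after rescaling, along subsequences, to KP-I ground states [BGS2].
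- For small speed, Liu and Wei [LW2] constructed waves with $k(k+1)/2$ vortex pairs for $k\le34$. For larger $k$ their result is conditional.
- Liu, Wang, Wei and Yang [LWWY] showed that a nondegenerate lump generates a transonic wave.
- The lump of order one is nondegenerate and has Morse index 1 [LW1]. Order two, with index 4, is treated in [LWY2], which also sketches an approach to higher orders. Nondegeneracy for all orders is recorded as a conjecture in [GW, Lemma 1.1].

### New results

**Theorem 1.** For every $k\ge1$ there are $c_k<\sqrt2$ and smooth, nowhere vanishing, finite-energy solutions $U_{k,c}$ of (1.1), for $c\in(c_k,\sqrt2)$, with the following properties.

(a) The map $c\mapsto(\eta,\nabla\varphi)\in H^2$ is real-analytic. For an even lump $N_k$ of order $k$,
$$\varepsilon^{-2}\eta(x/\varepsilon,\sqrt2\,y/\varepsilon^2)=N_k+O(\varepsilon)\quad\text{in }H^2.$$

(b) $E=ne_*\varepsilon+O(\varepsilon^2)$, $P=np_*\varepsilon+O(\varepsilon^2)$, and $dP/d\varepsilon=np_*+O(\varepsilon)$.

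(c) The Morse index of $E-cP$ at $U_{k,c}$ is at least $k^2$.

In particular, the number of geometrically distinct waves of speed $c$ tends to infinity as $c\uparrow\sqrt2$.

**Theorem 2.** Uniqueness below is up to translations and constant phases.

(a) If $U_j$ are nonconstant solutions with $\varepsilon_j\to0$ and $E(U_j)/\varepsilon_j\to\ell<\infty$, then $\ell/e_*$ is a positive integer.

(b) Let $1<\Lambda<2$. For small $\varepsilon$, $U_{1,c}$ is the only nonconstant solution with $E\le\Lambda e_*\varepsilon$.

(c) For every small $\mathfrak p>0$, the minimizer of $E$ with momentum $\mathfrak p$ is unique and lies on the branch $U_{1,c}$.

For the spectral theorem we use the normalization
$$v_{xxxx}+3(v_x^2)_x-12\Delta v=0,\qquad u=v_x.\tag{1.3}$$
Then $N=\frac1{12}u(\cdot/\sqrt{12})$ solves (1.2). Let $\mathcal H$ be the Hilbert space of real functions, modulo constants, with $\|f\|_{\mathcal H}^2=\int f_{xx}^2+12|\nabla f|^2<\infty$. Test functions are dense in $\mathcal H$. Set
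$$Lf=f_{xxxx}-12\Delta f+6(uf_x)_x,\qquad Q(f)=\|f\|_{\mathcal H}^2-6\int uf_x^2 .$$
Section 2 associates a lump $u_h$ of order $k$ with each odd complex polynomial $h$ of degree less than $2k$.

**Theorem 3.** For all $k$ and $h$, the kernel of $L$ in $\mathcal H$ has dimension $2k$, and $Q$ has Morse index $k^2$. For $h=0$, the lump is even in $x$ and in $y$, and $f_x$ is odd under $(x,y)\mapsto(-x,-y)$ for every $f\in\ker L$.

Thus the even lump is nondegenerate among even functions, which is the form of the conjecture used in [GW]. The threshold $c_k$ depends on $k$, so we do not obtain infinitely many waves at one fixed speed.

### Method

We follow the idea used for water waves by Gui, Lai, Liu, Wei and Yang [GLLWY], and earlier in [LWWY]. One keeps the full dispersion, inverts the linearization at a lump in a symmetry class, and applies a contraction argument.

The new ingredient is Theorem 3. We show that the Cauchy data of a kernel element on a horizontal line are orthogonal to all squared eigenfunctions of the Lax pair. On a distant line, this relation is a small perturbation of an Euler differential equation with explicit exponents.

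## 2. Lumps and squared eigenfunctions

Write $z=x+iy$ and $r=|z|$. We use the Baker–Akhiezer method of [DKMM].

### 2.1. Construction

Near $\lambda=0$ let $\kappa(\lambda)=\lambda+\sqrt{1-\lambda^2/3}$. Then $\kappa(\lambda)^3-3\kappa(\lambda)$ is even in $\lambda$.

Let $W$ be the space of germs $\sum_{m\ge-k}w_m\lambda^m$ with
$$w_{-k+1}=w_{-k+3}=\dots=w_{k-1}=0.$$
Such a germ has parity $(-1)^k$ up to $O(\lambda^{k+1})$. So $W$ is stable under multiplication by even holomorphic germs, and the product of two elements of $W$ has zero residue.

For real $x,y$ we seek a function of $\kappa\in\mathbb C$,
$$\psi=e^{\kappa x+i\kappa^2y/2}\mu,\qquad \mu=1+\sum_{j=1}^k\Big(\frac{a_j}{(\kappa-1)^j}+\frac{b_j}{(\kappa+1)^j}\Big),$$
such that
$$\sqrt{\kappa'(\lambda)}\,e^{h(\lambda)}\psi(\kappa(\lambda))\in W,\qquad \sqrt{\kappa'(\lambda)}\,e^{-\bar h(\lambda)}\psi(-\kappa(\lambda))\in W.\tag{2.1}$$
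Here $\bar h$ has the conjugate coefficients. These are $2k$ linear equations for the $a_j,b_j$.

Put $\psi^*(\kappa)=\overline{\psi(-\bar\kappa)}$, and define $\mu^*$ likewise. The second condition says that $\sqrt{\kappa'}e^{-h}\psi^*(\kappa(\lambda))\in W$. Hence $\psi\psi^*=\mu\mu^*$ has zero residue at $\kappa=1$ and, by symmetry, at $\kappa=-1$.

For a solution of the homogeneous system, $\mu=O(1/\kappa)$ at infinity. Closing the contour then gives $\int_{\mathbb R}|\mu(it)|^2dt=0$, so $\mu=0$. Therefore (2.1) is uniquely solvable at every real point, and the $a_j,b_j$ are smooth rational functions of $(x,y)$.

Expand $\mu=1+\mu_1/\kappa+\mu_2/\kappa^2+\cdots$. The residues of $\mu\mu^*$ sum to $\mu_1-\bar\mu_1$, so $\mu_1$ is real. Define
$$v=-2\mu_1=-2(a_1+b_1),\qquad u=u_h=v_x.$$

To identify the tau function, write $\mu=(\kappa^2-1)^{-k}(\kappa^{2k}+\sum_{j<2k}d_j\kappa^j)$, so that $d_{2k-1}=\mu_1$. Conditions (2.1) become
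$$\partial_x^{2k}\phi_l+\sum_jd_j\partial_x^j\phi_l=0,\qquad 1\le l\le2k.$$
Each $\phi_l$ is $e^{\pm x+iy/2}$ times a polynomial, and each sign occurs $k$ times. Their Wronskian is therefore $e^{iky}\tau$, where $\tau$ is a polynomial without real zeros. Abel's formula gives $v=2\partial_x\log\tau$.

We claim that
$$(2i\partial_y+\partial_x^2+u)\psi=0,\tag{2.2}$$
$$\big(\partial_x^3+(\tfrac32u-3)\partial_x+\tfrac34u_x-\tfrac{3i}2v_y\big)\psi=(\kappa^3-3\kappa)\psi.\tag{2.3}$$
In each case the difference of the two sides satisfies (2.1), and its rational factor is $O(1/\kappa)$. It therefore vanishes. To check the decay for (2.3), use the consequence $2i\mu_{1,y}+2\mu_{2,x}+\mu_{1,xx}+u\mu_1=0$ of (2.2).

The commutator of the operators on the left of (2.2) and (2.3) is multiplication by $-\frac14$ times the left side of (1.3). It annihilates $\psi$, so (1.3) holds.

If $h=0$, uniqueness gives
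$$\psi(x,y,\kappa)=\psi(-x,y,-\kappa)=\overline{\psi(x,-y,\bar\kappa)}.$$
Hence $u_0$ is even in both variables, and $\psi^*(z,\kappa)=\psi(-z,\kappa)$.

### 2.2. Solutions of the linearized equation

Suppose $\kappa_+^3-3\kappa_+=\kappa_-^3-3\kappa_-$. Evaluate $\psi$ at $\kappa_+$ and $\psi^*$ at $\kappa_-$, and put
$$F=\psi\psi^*,\qquad \tilde F=\tfrac i2(\psi_x\psi^*-\psi\psi_x^*),\qquad \Sigma=\psi_{xxx}\psi^*+\psi\psi^*_{xxx}.$$
Equation (2.2) and its conjugate give $F_y=\tilde F_x$ and $12\tilde F_y=F_{xxx}-4\Sigma-6u_xF$. Equation (2.3) and its conjugate give $\Sigma=(3-\frac32u)F_x-\frac32u_xF$. Thus
$$F_y=\tilde F_x,\qquad 12\tilde F_y=(\partial_x^2+6u-12)F_x,\tag{2.4}$$
and $LF=0$.

Take $\kappa_\pm=\kappa(\pm\lambda)$ and expand $F=\sum_{m\ge-2k}F_m\lambda^m$. Each $F_m$ is a smooth rational solution of $LF_m=0$. When $h=0$, we have $F_m(-z)=(-1)^mF_m(z)$.

### 2.3. Large scales

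Put
$$z=\omega/\delta,\quad\lambda=\delta\zeta,\quad g(\zeta)=h(\delta\zeta),\quad a_j=\delta^jA_j,\quad b_j=\delta^jB_j .$$
Cancel the factors $e^{\pm x+iy/2}$ in (2.1) and expand in $\zeta$. The resulting system for $(A,B)$ has coefficients polynomial in $\delta,\omega,\bar\omega$ and the coefficients of $g,\bar g$. Its determinant is $\mathcal T=\mathrm{const}\cdot\delta^{2n}\tau$.

Regard $g$ as an independent parameter. At $\delta=0$ the system splits into
$$e^{g}\Psi\in W,\qquad \Psi=e^{\omega\zeta}\Big(1+\sum_{j=1}^kA_j\zeta^{-j}\Big),\tag{2.5}$$
and the conjugate system for $B$. Up to sign, the determinant of (2.5) is the Wronskian
$$\Theta(\omega)=\operatorname{Wr}(S_1,S_3,\dots,S_{2k-1}),\qquad e^{\omega\zeta+g(\zeta)}=\sum_mS_m(\omega)\zeta^m.$$
So $\mathcal T|_{\delta=0}=\pm|\Theta|^2$. Where $\Theta\neq0$, the solution is analytic in all parameters up to $\delta=0$. At $\delta=0$ we have $B=\bar A$ and $F=\Psi^2$.

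For $g=0$, $\Theta$ is a nonzero multiple of $\omega^n$, and $\Psi=\mathcal B(\omega\zeta)$, where
$$\mathcal B(t)=e^t\sum_{j=0}^k\alpha_jt^{-j},\qquad\alpha_j=\frac{(k+j)!}{j!\,(k-j)!\,(-2)^j}.$$
Indeed, $\mathcal B''=(1+k(k+1)t^{-2})\mathcal B$, and the resulting recurrence for the Laurent coefficients shows that $\mathcal B\in W$. Write
$$\mathcal B(t)^2=e^{2t}\sum_{d=0}^{2k}\beta_dt^{-d}=\sum_{m\ge-2k}\gamma_mt^m.$$

For fixed $h$ take $\delta=1/r$, so that $g=O(\delta)$. It follows that $\tau$ has leading part $\mathrm{const}\cdot r^{2n}$, and
$$a_j=\alpha_jz^{-j}+O(r^{-j-1}),\quad b_j=\alpha_j\bar z^{-j}+O(r^{-j-1}),\quad F_m=\gamma_mz^m+O(r^{m-1}).\tag{2.6}$$
Each derivative gains a factor $r^{-1}$. The estimates are uniform for bounded $h$.

**Lemma 4.** The monic polynomial
$$\Pi(t)=\sum_{d=0}^{2k}2^d\beta_d\prod_{l=0}^{2k-d-1}(t-l)$$
has the roots $1,3,\dots,2k-1$ and $2k+2,2k+4,\dots,4k$. Moreover, $\gamma_m=0$ exactly when $m$ is negative and odd, or $m\in\{2,4,\dots,2k\}$.

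*Proof.* If $\mathcal B''=q\mathcal B$, then $(\mathcal B^2)'''=4q(\mathcal B^2)'+2q'\mathcal B^2$. Hence
$$(m-1)(m+2k)(m-2k-2)\gamma_m=4(m-2)\gamma_{m-2}.$$
This gives the $2k$ stated zeros. Expanding $e^{2t}$ gives $\gamma_m=2^m\Pi(m+2k)/(m+2k)!$. Since $\deg\Pi=2k$, there are no other zeros. ∎

## 3. The kernel

By (2.6) and Lemma 4, the real and imaginary parts of $F_{-2},F_{-4},\dots,F_{-2k}$ are $2k$ independent elements of $\ker L\subset\mathcal H$. They are even under $z\mapsto-z$ when $h=0$. The kernel assertions of Theorem 3 therefore follow once we prove $\dim\ker L\le2k$.

Let $f\in\ker L$. Then $\nabla f$ is obtained from $uf_x$ by the bounded Fourier multiplier $6\xi_1(\xi_1,\xi_2)/(\xi_1^4+12|\xi|^2)$. Its first component is $O(\langle\xi\rangle^{-1})$. Iterating gives $\nabla f\in H^m(\mathbb R^2)$ for all $m$.

In the rest of this section $\xi\in\mathbb R$, $\hat w(\xi)=\int e^{i\xi x}w\,dx$, and $s(\xi)=\sqrt{1+\xi^2/12}$. Unmarked norms are those of $L^2(\mathbb R)$.

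### Step 1. The gradient on one horizontal line determines $f$

The function $\phi=f_y+is(D_x)f_x$ satisfies
$$\phi_y=S\phi+e,\qquad S=is(D_x)\partial_x,\qquad e=\tfrac12(uf_x)_x .$$
Here $S$ is self-adjoint and $\|e\|\le C\|\phi\|$. We use the logarithmic convexity argument of Agmon and Nirenberg. Where $\phi\ne0$, put $\nu=\langle S\phi,\phi\rangle/\|\phi\|^2$. Then
$$\nu'=2\,\frac{\|(S-\nu)\phi\|^2+\operatorname{Re}\langle(S-\nu)\phi,e\rangle}{\|\phi\|^2}\ge-\frac{C^2}2,\qquad(\log\|\phi\|)'\ge\nu-C.$$
So $\phi$ cannot reach zero at a finite larger value of $y$. The same holds with $y$ reversed. Hence, if $\nabla f$ vanishes on one horizontal line, it vanishes identically.

### Step 2. Orthogonality

For $\xi\neq0$ take $\kappa_\pm=s(\xi)\pm i\xi/2$ in §2.2. Then
$$F=e^{i\xi x-\xi sy}G,\qquad\tilde F=ie^{i\xi x-\xi sy}(sG+H),$$
where $G=\mu\mu^*$ and $H=\frac12(\mu_x\mu^*-\mu\mu_x^*)$.

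Integrate $F$ and $\tilde F$ against a test function of $\xi$ supported in one open half-line. The results are Schwartz in $x$. They decay exponentially as $y\operatorname{sgn}\xi\to+\infty$. By (2.4) and $Lf=0$, these averaged functions satisfy
$$\frac d{dy}\int(f_yF+f_x\tilde F)\,dx=\frac1{12}\int\big[(\mathcal Af_x)_xF+f_x\mathcal AF_x\big]dx=0,$$
where $\mathcal A=\partial_x^2+6u-12$. The integral tends to zero in one direction, so it is identically zero. Thus, for every $y$ and almost every $\xi$, in the sense of Plancherel,
$$\int e^{i\xi x}\big[(f_y+isf_x)G+if_xH\big]dx=0.\tag{3.1}$$

The four functions $\xi/(\kappa_\pm-1)$ and $\xi/(\kappa_\pm+1)$ are smooth on $\mathbb R$ and bounded by 2. We can therefore write finite sums
$$G=1+\sum_l\xi^{-d_l}M_l(\xi)\rho_l(x,y),\qquad H=\sum_l\xi^{-d_l}M_l(\xi)\tilde\rho_l(x,y),$$
with $1\le d_l\le2k$ and $M_l$ smooth and bounded.

By (2.6), there are functions $\rho_l^0$, homogeneous of degree $-d_l$, such that $\rho_l-\rho_l^0$, $\partial_x\rho_l$ and $\tilde\rho_l$ are $O(r^{-d_l-1})$. Furthermore,
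$$1+\sum_l\xi^{-d_l}M_l(0)\rho_l^0=\sum_{d=0}^{2k}\beta_d(i\xi z/2)^{-d}.\tag{3.2}$$

### Step 3. A distant line

Put $y=1/\delta$, $x=X/\delta$ and $\xi=\delta\sigma$. Let $w_1(X)=f_y$, $w_2(X)=f_x$, $w=w_1+iw_2$, and $s_\delta=s(\delta\sigma)$. Then (3.1) becomes
$$\hat w_1+is_\delta\hat w_2+\sum_l\frac{M_l(\delta\sigma)}{\sigma^{d_l}}\Big(\widehat{\rho_l^\delta w_1}+is_\delta\widehat{\rho_l^\delta w_2}+i\widehat{\tilde\rho_l^\delta w_2}\Big)=0.\tag{3.3}$$
The rescaled coefficients satisfy
$$|\rho_l^\delta-\rho_l^0(X,1)|+|\tilde\rho_l^\delta|\le C\delta\langle X\rangle^{-d_l},\qquad|\partial_X\rho_l^\delta|\le C.$$

Multiply (3.3) by $\sigma$ and take the $L^2$ norm over $|\sigma|\ge1$. The cross term between $\hat w_1$ and $is_\delta\hat w_2$ vanishes, because $w_1,w_2$ are real. Since $1\le s_\delta\le1+\delta|\sigma|$, we obtain $\|w'\|\le C\|w\|+C\delta\|w'\|$. So, for small $\delta$,
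$$\|w'\|\le C\|w\|.\tag{3.4}$$

Let $\mathcal Z=L^2(\mathbb R)\oplus\operatorname{span}\{\sigma^{-1},\dots,\sigma^{-2k}\}$, with a direct-sum norm. If $1\le d\le2k$ and $|\rho|\le\langle X\rangle^{-d}$, then $\widehat{\rho w}\in H^d$. Subtracting a Taylor polynomial at $0$ and applying Hardy's inequality gives
$$\|\sigma^{-d}M\widehat{\rho w}\|_{\mathcal Z}\le C\Big(\|M\|_{C^{2k}[-1,1]}+\sup_{|\sigma|\ge1}|M(\sigma)/\sigma|\Big)\|w\|.\tag{3.5}$$
In particular,
$$Tw=\sum_{d=0}^{2k}\beta_d(i\sigma/2)^{-d}\,\widehat{(X+i)^{-d}w}$$
defines a bounded operator $L^2\to\mathcal Z$.

By (3.2), $Tw$ is the left side of (3.3) at $\delta=0$. For $M=M_l(\delta\sigma)-M_l(0)$ and for $M=s_\delta M_l(\delta\sigma)-M_l(0)$, the bracket in (3.5) is $O(\delta)$. Also $\|(s_\delta-1)\hat w_2\|\le C\delta\|w\|$ by (3.4). Subtracting (3.3) from $Tw$ yields
$$\|Tw\|_{\mathcal Z}\le C\delta\|w\|,\tag{3.6}$$
with $C$ independent of $f$ and $\delta$.

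### Step 4. The model operator

**Lemma 5.** $T$ has closed range, and $\dim_{\mathbb C}\ker T=k$.

*Proof.* The map $w\mapsto V=\widehat{(X+i)^{-2k}w}$ is an isomorphism $L^2\to H^{2k}$. Multiplication by $X+i$ becomes $-i(\partial_\sigma-1)$. Hence $Tw=(-1)^k\mathcal EV$, where
$$\mathcal EV=\sum_d2^d\beta_d\sigma^{-d}(\partial_\sigma-1)^{2k-d}V=e^\sigma\sigma^{-2k}\,\Pi(\sigma\partial_\sigma)(e^{-\sigma}V).$$

Suppose $\mathcal EV=0$. On each half-line, $V$ is a combination of the functions $e^\sigma\sigma^t$ with $\Pi(t)=0$. Square integrability forces $V=0$ for $\sigma>0$. Since $V\in C^{2k-1}$, only the roots $t=2k+2,\dots,4k$ can occur for $\sigma<0$. These give a kernel of dimension $k$.

If the range were not closed, there would be $V_j\rightharpoonup0$ with $\|V_j\|_{H^{2k}}=1$ and $\mathcal EV_j\to0$ in $\mathcal Z$. After an $o(1)$ correction, the derivatives of $V_j$ of order less than $2k$ vanish at $0$. Then $\mathcal EV_j\to0$ in $L^2$.

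Let $\chi\in C_c^\infty$ equal 1 near $0$. The commutator $[\mathcal E,\chi]:H^{2k}\to L^2$ is compact. So both $\mathcal E(\chi V_j)$ and $\mathcal E((1-\chi)V_j)$ tend to zero in $L^2$.

The operator $(\mathcal E-(\partial_\sigma-1)^{2k})(1-\chi)$ is compact, and $(\partial_\sigma-1)^{2k}:H^{2k}\to L^2$ is invertible. Hence $(1-\chi)V_j\to0$ in $H^{2k}$.

By Lemma 4, $\Pi$ has no zero on $\operatorname{Re}t=2k-\frac12$. The Mellin–Plancherel theorem therefore gives
$$\|Y^{(2k)}\|\le C\|\sigma^{-2k}\Pi(\sigma\partial_\sigma)Y\|,\qquad Y\in C_c^\infty(\mathbb R\setminus\{0\}).$$
By density and Hardy's inequality, this applies to $Y=e^{-\sigma}\chi V_j$. So $\chi V_j\to0$ in $H^{2k}$ as well, a contradiction. ∎

By Lemma 5, $\|w\|\le C\|Tw\|_{\mathcal Z}$ for $w\perp\ker T$. Fix $\delta$ small. If $f\in\ker L$ satisfies the $2k$ real conditions $w\perp\ker T$, then (3.6) forces $w=0$. Step 1 gives $f=0$ in $\mathcal H$. Thus $\dim\ker L=2k$.

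## 4. The Morse index

The form $Q$ is represented on $\mathcal H$ by $I-\mathcal K_u$, where $\|\mathcal K_u\|\le\frac12\|u\|_\infty$. The operator $\mathcal K_u$ is compact, because $u$ decays and $\|f_x\|_{H^{1/2}}\le C\|f\|_{\mathcal H}$.

By §2, the map $h\mapsto u_h\in L^\infty$ is continuous. Since the nullity is constant, the Morse index does not depend on $h$. For the classical lump
$$u^1=2\partial_x^2\log(x^2+y^2+\tfrac14),$$
the index is 1 [LW1]. For $k\ge2$ we let the lump split into distant copies of $u^1$, an idea used for $k=2$ in [LWY2].

Fix $g(\zeta)=-\frac43\zeta^3$, take $h(\lambda)=g(\lambda/\delta)$, and let $\delta\to0$. Now $\Theta$ is a multiple of the $k$-th Yablonskii–Vorob'ev polynomial [KO]. This polynomial has $n$ simple roots $\omega_1,\dots,\omega_n$ [FOU].

### Step 1. Splitting

We claim that there are points $z_j=\omega_j/\delta+O(1)$ with
$$\Big\|u-\sum_ju^1(\cdot-z_j)\Big\|_\infty\to0.\tag{4.1}$$
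On compact sets of $\omega$ avoiding the roots, §2.3 gives $u=O(\delta^2)$. For large $|\omega|$, apply §2.3 with scale $1/r$. The corresponding polynomial $g(\zeta/|\omega|)$ is small, so $u=O(r^{-2})$ uniformly in $\delta$.

At $(\omega,\delta)=(\omega_j,0)$ both blocks of the linear system are singular. So $\mathcal T$ vanishes there to second order. Put $\omega=\omega_j+\delta z'$. Since $\mathcal T|_{\delta=0}=\pm|\Theta|^2$, the polynomial $\delta^{-2}\mathcal T$ converges to a nonzero multiple of
$$\tau_0=(x'-x_0)^2+(y'-y_0)^2+t_0,$$
with complex constants $x_0,y_0,t_0$. Taylor's formula also gives $|\mathcal T|\asymp|\omega-\omega_j|^2$, and hence $u=O(|z'|^{-2})$, for $C\le|z'|\le(C\delta)^{-1}$.

Away from the zeros of $\tau_0$, the limit $2\partial_x\log\tau_0$ of $v$ is real and solves (1.3). Reality forces $x_0,y_0,t_0\in\mathbb R$. The left side of (1.3) equals $\partial_x[(24-96t_0)\tau_0^{-2}]$, so $t_0=\frac14$. This proves (4.1).

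Approximate $\mathcal K_{u^1}$ by finite-rank spectral truncations. Their eigenfunctions, translated to distinct $z_j$, become orthogonal as $\delta\to0$. By (4.1), there is then $\theta>0$ such that $I-\mathcal K_u$ has:

- $n$ eigenvalues below $-\theta$;
- $2n$ eigenvalues tending to zero;
- all its remaining spectrum above $\theta$.

Exactly $2k$ of the small eigenvalues are zero. We now determine the signs of the others.

### Step 2. A complex symmetric matrix

Write $\Psi^2=\sum_m\Phi_m(\omega)\zeta^m$, and let $\mathcal V$ be the complex span of the rational functions $\Phi_m$. Rescaling $\zeta$ shows that $\Phi_m=\gamma_m\omega^m+O(|\omega|^{m-1})$ at infinity.

As in §2.1, Abel's formula gives $A_1=-\Theta'/\Theta$, and uniqueness in (2.5) gives
$$\Psi_{\omega\omega}=(\zeta^2+2A_1')\Psi.$$
With $t=\omega-\omega_j$, write $2A_1'=2t^{-2}+\sum_{l\ge0}V_{j,l}t^l$. By Cramer's rule, $\Psi=\sum_{l\ge-1}\psi_lt^l$. The differential equation gives
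$$\psi_0=0,\qquad-2\psi_1=(\zeta^2+V_{j,0})\psi_{-1},\qquad4\psi_3=(\zeta^2+V_{j,0})\psi_1+V_{j,2}\psi_{-1}.$$
Thus $\Psi^2$ has no residue at $\omega_j$, and its $t^2$ coefficient is $\frac12V_{j,2}$ times its $t^{-2}$ coefficient.

Consequently each $\Phi\in\mathcal V$ has the form $\Phi_++\Phi_-$, where $\Phi_+$ is a polynomial, $\Phi_-=\sum_jq_j(\omega-\omega_j)^{-2}$, and
$$\Phi_+''(\omega_j)=V_{j,2}\,q_j-6\sum_{l\ne j}\frac{q_l}{(\omega_j-\omega_l)^4}=:(\mathsf Mq)_j.$$
The matrix $\mathsf M$ is complex symmetric.

By Lemma 4, the polynomials $\Phi_+$ form a subspace of codimension at most $k$ in $\mathbb C[\omega]$. So the vectors $\mathsf Mq$ span a space of dimension at least $n-k$. On the other hand, $\Phi_{-2},\dots,\Phi_{-2k}$ give $k$ independent vectors $q\in\ker\mathsf M$. Hence $\Phi\mapsto q$ maps $\mathcal V$ onto $\mathbb C^n$, and $\operatorname{rank}\mathsf M=n-k$.

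It follows that the real form $\operatorname{Re}(q^T\mathsf Mq)$ has $n-k$ positive and $n-k$ negative squares.

### Step 3. Test functions

For $\Phi=\sum t_m\Phi_m$, put $f=\operatorname{Re}\sum t_m\delta^mF_m$. Then $Lf=0$. By §2.3, $f(\omega/\delta)\to\operatorname{Re}\Phi$ smoothly on compact sets avoiding the roots.

Choose $\chi\in C_c^\infty$ equal to 1 on a disc containing the roots, and set
$$b=\operatorname{Re}(\chi\Phi-\Phi_-),\qquad f_\delta(z)=\chi(\delta z)f(z)-b(\delta z).$$
The function $b$ is smooth and is $O(|\omega|^{-2})$ at infinity. It equals $\operatorname{Re}\Phi_+$ on the disc.

We have $L(\chi(\delta\cdot)f)=\delta^2e_\delta(\delta\cdot)$. Here $e_\delta$ has mean zero, is supported in a fixed annulus, and converges uniformly to $-12\Delta b$. Also, $\partial_x^2[b(\delta\cdot)]$ and $u\,\partial_x[b(\delta\cdot)]$ tend to zero in $L^2$, the latter by (4.1).

By Poincaré's inequality and the scale invariance of the Dirichlet norm, $Lf_\delta\to0$ in $\mathcal H^*$. Expanding $Q$ gives
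$$Q(f_\delta)\to-12\int\Delta b\,(\chi\operatorname{Re}\Phi-2b)-12\int b\,\Delta b=-12\int\Delta b\,\operatorname{Re}\Phi_-.$$
Differentiating $b=\frac1{2\pi}\log|\cdot|*\Delta b$ twice at $\omega_j$ gives $\int\Delta b\,(\omega-\omega_j)^{-2}=-2\pi\Phi_+''(\omega_j)$. Therefore
$$Q(f_\delta)\to24\pi\operatorname{Re}(q^T\mathsf Mq).$$

Let $\mathsf P$ be the spectral projection for the $2n$ small eigenvalues. The spectral gap gives $(I-\mathsf P)f_\delta\to0$, so $Q(\mathsf Pf_\delta)$ has the same limit.

Apply this construction linearly on two real subspaces of $\mathcal V$ of dimension $n-k$, on which the limit is respectively positive and negative definite. At least $n-k$ small eigenvalues are then positive, and at least $n-k$ are negative. Together with the $2k$ zeros, these account for all $2n$.

The Morse index is therefore $n+(n-k)=k^2$. This completes the proof of Theorem 3. ∎

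## 5. Proof of Theorem 1

### 5.1. A fixed-point equation

For $U=\sqrt{1-\eta}\,e^{i\varphi}$, equation (1.1) is equivalent to
$$\Delta\varphi=\tfrac c2\partial_1\eta+\operatorname{div}(\eta\nabla\varphi),$$
$$(2-\Delta)\eta-2c\,\partial_1\varphi=2\eta^2-2c\,\eta\,\partial_1\varphi+2(1-\eta)|\nabla\varphi|^2+\frac{|\nabla\eta|^2}{2(1-\eta)}.$$
Define $\mathbf w=(N,\mathbf V,\mathbf G)$ by
$$(\eta,\nabla\varphi,\nabla\eta)(x_1,x_2)=\varepsilon^2\,\mathbf w(\varepsilon x_1,\varepsilon^2x_2/\sqrt2).$$
Let $\mathcal N_\varepsilon(\mathbf w)=(\mathcal F,\mathbf Y)$, where $\mathbf Y=N\mathbf V$ and
$$\mathcal F=2N^2-2cNV_1+2(1-\varepsilon^2N)|\mathbf V|^2+\frac{|\mathbf G|^2}{2(1-\varepsilon^2N)}.$$
With $\nabla$ corresponding to $i\xi$, introduce the Fourier multipliers
$$\mathbf m=(\xi_1,\varepsilon\xi_2/\sqrt2),\qquad\mathbb P_\varepsilon=\frac{\mathbf m\mathbf m^T}{|\mathbf m|^2},\qquad K_\varepsilon=\frac{|\mathbf m|^2}{|\mathbf m|^4+|\xi|^2}.$$
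Kernels of this type appear in [BGS2].

For $\mathbf w\in H^2$, the first equation says that $\mathbf V=\mathbb P_\varepsilon(\frac c2N\mathbf e_1+\varepsilon^2\mathbf Y)$. Insert this in the second, and use $2-c^2\xi_1^2/|\mathbf m|^2=\varepsilon^2|\xi|^2/|\mathbf m|^2$. The system becomes
$$\mathbf w=\mathbb M_\varepsilon\mathcal N_\varepsilon(\mathbf w),\tag{5.1}$$
where
$$\mathbb M_\varepsilon(\mathcal F,\mathbf Y)=\big(Z,\ \tfrac c2\mathbb P_\varepsilon\mathbf e_1Z+\varepsilon^2\mathbb P_\varepsilon\mathbf Y,\ i\varepsilon\mathbf mZ\big),\qquad Z=K_\varepsilon(\mathcal F+2c\,\mathbf e_1\cdot\mathbb P_\varepsilon\mathbf Y).$$

Conversely, let $\mathbf w\in H^2$ be a real solution of (5.1) with $\varepsilon^2\|N\|_\infty<1$. In the original coordinates, $\mathbf V$ is curl-free and $\varepsilon^2\mathbf G=\nabla\eta$. We obtain a finite-energy solution of (1.1), which is smooth by elliptic regularity.

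Since $|\xi_1|\le|\mathbf m|\le|\xi|$, we have
$$(1+|\xi|+|\mathbf m|^2)K_\varepsilon\le3,\qquad|K_\varepsilon-K_0|\le\tfrac12\varepsilon^2,\qquad K_\varepsilon|\mathbb P_\varepsilon-\mathbb P_0|\le C\frac{\varepsilon|\xi_2||\mathbf m|}{|\xi|^2}\le C\varepsilon.$$
Therefore
$$|\mathbb M_\varepsilon|\le\frac C{1+\xi_1^2+|\xi_2|}+C\varepsilon^2,\qquad|\mathbb M_\varepsilon-\mathbb M_0|\le C\varepsilon.\tag{5.2}$$
For the last component we used $\varepsilon|\mathbf m|K_\varepsilon\le K_\varepsilon+\varepsilon^2$.

These bounds persist for small complex $\varepsilon$ with $|\arg\varepsilon|<\pi/16$, if $|\mathbf m|^2$ is read as $\mathbf m\cdot\mathbf m$. Indeed, all terms in the denominators then have arguments of modulus less than $\pi/4$. In this sector $\mathbb M_\varepsilon$ is a holomorphic family of bounded operators on $H^2$.

### 5.2. Existence

At $\varepsilon=0$, (5.1) reads
$$\mathbf w=(N,N\mathbf e_1/\sqrt2,0),\qquad N=3K_0N^2,\tag{5.3}$$
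which is (1.2). Let $\mathbf w_k$ be the solution given by $N_k=\frac1{12}u_0(\cdot/\sqrt{12})$. Let $\mathsf D$ be the derivative of $\mathbb M_0\mathcal N_0$ at $\mathbf w_k$. It is compact on $H^2$, because $K_0$ gains one derivative and $N_k$ decays with all its derivatives.

An element of $\ker(I-\mathsf D)$ is determined by its first component, which solves $\dot N=6K_0(N_k\dot N)$. After dilation by $\sqrt{12}$, define $f\in\mathcal H$ by $(f,\phi)_{\mathcal H}=6\int u_0\dot N\phi_x$ for all $\phi\in\mathcal H$. Then $f_x=\dot N$ and $Lf=0$. By Theorem 3, $\dot N$ is odd under $z\mapsto-z$.

Hence $I-\mathsf D$ is invertible on the subspace where $N,\mathbf V$ are even and $\mathbf G$ is odd. This subspace is preserved by (5.1). By (5.2), the map
$$\mathbf w\mapsto\mathbf w-(I-\mathsf D)^{-1}\big(\mathbf w-\mathbb M_\varepsilon\mathcal N_\varepsilon(\mathbf w)\big)$$
is a contraction on a small ball about $\mathbf w_k$ in the complexified subspace, uniformly for small $\varepsilon$ in the sector.

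Its fixed point $\mathbf w_{k,\varepsilon}$ is holomorphic in $\varepsilon$ and real for real $\varepsilon$. Using Cauchy's estimate for the derivative, we obtain for real $\varepsilon$
$$\|\mathbf w_{k,\varepsilon}-\mathbf w_k\|_{H^2}\le C\varepsilon,\qquad\|\partial_\varepsilon\mathbf w_{k,\varepsilon}\|_{H^2}\le C.\tag{5.4}$$
This defines $U_{k,c}$.

In the original coordinates the branch is continuous in $H^2$, and the multipliers depend analytically on $c\in(0,\sqrt2)$. The linearization is conjugate to the scaled one, so it is invertible in the symmetry class. The analytic implicit function theorem now gives (a). Testing the equations with the derivative of the branch gives
$$dE=c\,dP.\tag{5.5}$$

### 5.3. Energy and index

Let $N$ be any lump of order $k$, and let $R\to\infty$. Away from the origin, $R^2N(R\,\cdot)\to4n\,\partial_x^2\log r$. By (5.3), its distributional limit is $\frac3{2\pi}(\int N^2)\,\partial_x^2\log r$. Hence
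$$\int N^2=\frac{8\pi n}3.\tag{5.6}$$
Moreover,
$$E=\sqrt2\,\varepsilon\int\Big(\frac{N^2}4+\frac{(1-\varepsilon^2N)|\mathbf V|^2}2+\frac{|\mathbf G|^2}{8(1-\varepsilon^2N)}\Big),\qquad P=\frac\varepsilon{\sqrt2}\int NV_1.\tag{5.7}$$
Part (b) follows from (5.4), (5.6) and (5.7).

The density of $E-cP$ is
$$\frac{|\nabla\eta|^2}{8(1-\eta)}+\frac{(\eta-c\,\partial_1\varphi)^2}4+\frac{\varepsilon^2(\partial_1\varphi)^2}4+\frac{(\partial_2\varphi)^2}2-\frac{\eta|\nabla\varphi|^2}2 .$$
For $f\in C_c^\infty$, take the variation $\dot\varphi=\varepsilon f(\varepsilon x_1,\varepsilon^2x_2/\sqrt2)$, $\dot\eta=c\,\partial_1\dot\varphi$. The quadratic term of the action is
$$\frac{\sqrt2}4\,\varepsilon^3\Big(\int\big(f_{xx}^2+|\nabla f|^2-6N_kf_x^2\big)+o(1)\Big).$$
After dilation, the integral is a positive multiple of $Q$. By Theorem 3 and density, it is negative definite on a $k^2$-dimensional space of test functions. This proves (c). ∎

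## 6. Proof of Theorem 2

We use three known results.

**(F1)** Finite-energy solutions of (1.1) are bounded in every $C^m$, uniformly in the solution and in $c\in(0,\sqrt2)$. The functions $1-|U|^2$ and $\nabla U$ lie in every $H^m$. Also, $E-cP=\int|\partial_2U|^2$ [BGS1, G].

**(F2)** For each $\mathfrak p>0$, minimizers of $E$ with momentum $\mathfrak p$ exist. Each solves (1.1) for some $c\in(0,\sqrt2)$ [BGS1, CM].

**(F3)** Nonzero finite-energy solutions of (1.2) decay like $r^{-2}$ [dBS]. They are therefore lumps of some order, and those of order one are translates of $N_1$ [LWY1].

### Step 1. Uniform bounds

Consider nonconstant solutions with $E\to0$. By (F1) and interpolation, $\|\eta\|_\infty+\|\nabla U\|_\infty\to0$. So (5.1) applies, and $\varepsilon^2\|\mathbf w\|_\infty\to0$.

By (5.2), $\|\mathbf w\|_2\le C\|\mathbf w\|_\infty\|\mathbf w\|_2$. Hence
$$\|\mathbf w\|_\infty\ge1/C,\qquad\varepsilon\to0.\tag{6.1}$$

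Suppose also that $E\le C\varepsilon$. Then $\mathbf w$ is bounded in $L^2$, by (5.7). Moser's inequality, applied on coordinate lines, gives
$$\|\partial^m\mathcal N_\varepsilon(\mathbf w)\|_2\le C_m\|\mathbf w\|_\infty\|\partial^m\mathbf w\|_2,\qquad\partial\in\{\partial_x,\partial_y\}.$$
The contribution of the $C\varepsilon^2$ term in (5.2) can therefore be absorbed. We obtain
$$\|\mathbf w_{xx}\|_2+\|\mathbf w_y\|_2\le C\|\mathbf w\|_4^2,\qquad\|\mathbf w\|_{H^3}\le C\|\mathbf w\|_\infty\|\mathbf w\|_{H^2}.$$
Ladyzhenskaya's inequality now gives
$$\|\mathbf w\|_4^4\le C\|\mathbf w\|_2^2\|\mathbf w_x\|_2\|\mathbf w_y\|_2\le C\|\mathbf w_{xx}\|_2^{1/2}\|\mathbf w_y\|_2\le C\|\mathbf w\|_4^3.$$
So $\mathbf w$ is bounded in $L^4$, and then in $H^1$. Interpolation gives
$$\|\mathbf w\|_\infty\|\mathbf w\|_{H^2}\le C\|\mathbf w\|_{H^{3/2}}\|\mathbf w\|_{H^2}\le C\|\mathbf w\|_{H^3}^{3/4}.$$
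Thus $\mathbf w$ is bounded in $H^3$.

### Step 2. Quantization

Let $\mathbf w^{(j)}$ be such a sequence. By (5.2), every weak limit of translates solves (5.3). Such a limit is smooth and has finite KP-I energy. By (F3), it is zero or a lump.

Extract profiles in the usual way. Whenever the remainder does not tend to zero in $L^\infty$, translate to a point where it stays large and subtract the weak limit. By (6.1) there is at least one profile. By (5.6) and the $L^2$ bound, the process stops after finitely many steps. Along a subsequence,
$$\mathbf w^{(j)}=\sum_{l=1}^J\mathbf z_l(\cdot-z_l^j)+\mathbf r_j.$$
Here the $\mathbf z_l$ are nonzero solutions of (5.3), the centres separate, and $\|\mathbf r_j\|_\infty\to0$.

Since $\mathcal N_0$ is quadratic,
$$\mathcal N_0(\mathbf w^{(j)})-\sum_l\mathcal N_0(\mathbf z_l)(\cdot-z_l^j)\to0\quad\text{in }L^2.$$
Equations (5.1) and (5.2) give $\mathbf r_j\to0$ in $L^2$, and so in $H^2$. By (5.6) and (5.7), $E/\varepsilon\to e_*\sum_ln_l$ with positive integers $n_l$. This proves (a).

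### Step 3. Uniqueness

Suppose (b) fails along a sequence $\varepsilon_j\to0$. Since $\Lambda<2$, there is exactly one profile, and it has order one. After translation, $\mathbf w^{(j)}\to\mathbf w_1$ in $H^2$.

Choose the translations to minimize $\|\mathbf w^{(j)}-\mathbf w_1\|_2$. Then $\mathbf w^{(j)}-\mathbf w_1$ is $L^2$-orthogonal to $\partial_x\mathbf w_1$ and $\partial_y\mathbf w_1$. By parity, so is $\mathbf w_{1,\varepsilon_j}-\mathbf w_1$. By Theorem 3, these two derivatives span $\ker(I-\mathsf D)$.

Set $\mathbf d_j=\mathbf w^{(j)}-\mathbf w_{1,\varepsilon_j}$. Subtracting the two equations (5.1), and using that $I-\mathsf D$ is Fredholm, gives
$$\|\mathbf d_j\|_{H^2}\le C\|(I-\mathsf D)\mathbf d_j\|_{H^2}=o(\|\mathbf d_j\|_{H^2}).$$
So $\mathbf d_j=0$ for large $j$, a contradiction. This proves (b).

### Step 4. Minimizers

By Theorem 1(b), $P$ is strictly increasing in $\varepsilon$ on the first branch, for small $\varepsilon$. Integrate (5.5), using $c=\sqrt2-\varepsilon^2/(2\sqrt2)+O(\varepsilon^4)$. The point of this branch with momentum $\mathfrak p$ has energy
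$$\sqrt2\,\mathfrak p-(1+o(1))\frac{\mathfrak p^3}{6\sqrt2\,p_*^2}.$$

A minimizer with momentum $\mathfrak p$ has at most this energy. By (F1), its speed satisfies $c\,\mathfrak p\le E$. Its parameter $\varepsilon$ therefore obeys $\varepsilon^2\ge(1+o(1))\,\mathfrak p^2/(3p_*^2)$, and
$$E\le\sqrt2\,\mathfrak p\le(\sqrt3+o(1))\,e_*\varepsilon.$$
By (6.1), $\varepsilon\to0$ as $\mathfrak p\to0$. Since $\sqrt3<2$, part (b) places every minimizer on the first branch. The monotonicity of $P$ then determines its speed. This proves (c). ∎
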